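\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\pet}{\pi_1^{\rm \acute{e}t}}
\DeclareMathOperator{\Fdiv}{Fdiv}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\begin{document}

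\title[Steinberg groups as fundamental groups]{Steinberg groups as fundamental groups in characteristic $p>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F35, 14G17, 14B20, 19C09}
\keywords{Stratified bundles, fundamental groups, Steinberg groups}

\begin{abstract}
We show that for every finitely presented $\F_p$-algebra $R$ and every large $N$, there is a smooth projective surface in characteristic $p$ whose stratified bundles are the representations of the Steinberg group $\St_N(R)$. Its \'etale fundamental group is the profinite completion of $\St_N(R)$. In particular, the profinite completion of $SL_N(\F_p[t])$, and some infinite pro-$p$ groups, are fundamental groups of smooth projective surfaces.
\end{abstract}
\maketitle

\section{Introduction}

On a smooth complex projective variety, one finitely presented group, the topological fundamental group, governs both the finite \'etale covers and the $\sO$-coherent $\mathcal D$-modules. The former are its finite sets, the latter its linear representations. In this article we construct smooth projective surfaces over an algebraically closed field $k$ of characteristic $p>0$ which are governed in the same way by a discrete group, and we show that this group can be prescribed with great freedom.

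\medskip

Esnault and Srinivas single out the absence of such a group as the basic difficulty in characteristic $p$ (\cite[Rmk.~3.10]{ES16}). Their theorem on simply connected varieties, like \cite{EM10} before it and \cite{SZ25}, \cite{Lan25} after it, establishes consequences of its existence by other means. In general it does not exist: $\pet$ of a smooth projective variety is finitely presented as a profinite group (\cite{ESS22}), but need not be the completion of a finitely generated group, even away from $p$ (\cite{ESSt23}).

\medskip

Moreover, few fundamental groups have been determined. One knows those of abelian varieties, and that all finite groups occur (\cite{Ser58}). Already for projective curves of genus $\ge 2$ the group is unknown (see \cite{HOPS18}). Two questions arise:
\begin{itemize}
\item[i)] Which profinite groups are fundamental groups of smooth projective varieties over $k$?
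\item[ii)] For which discrete groups $\Gamma$ is the category $\Rep(\Gamma)$ of finite dimensional $k$-linear representations the category of stratified bundles on such a variety?
\end{itemize}

\medskip

Theorem~\ref{thm:second} asserts that {\it for any finitely presented associative $\F_p$-algebra $R$ and any $N\ge 1760$, there is a smooth projective surface over $k$ whose tensor category of stratified bundles is $\Rep(\St_N(R))$, and whose \'etale fundamental group is the profinite completion of $\St_N(R)$}. As far as we know, no infinite fundamental group of a smooth projective variety in characteristic $p$ had been identified with the completion of a finitely generated group.

\medskip

In Section~\ref{sec:app} we make three choices of $R$. The first one shows that $\prod_v SL_N(\sO_v)$ is a fundamental group, where $\sO_v$ runs through the completed local rings of $\A^1_{\F_p}$ at its closed points. The second one, which uses a semigroup constructed in \cite{IK14}, yields a surface whose fundamental group is an infinite pro-$p$ group. The third one, together with \cite{BW15}, shows that no algorithm decides whether a smooth projective surface over $\F_p$ is geometrically simply connected.

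\medskip

Theorem~\ref{thm:second} is a special case of Theorem~\ref{thm:first}, which concerns groups generated by $n$ finite $\F_p$-vector spaces, any two of which generate a nilpotent group of class $\le 2$. We pull back the Lang isogeny of a unipotent group to $\A^n$, and normalize a suitable toric compactification of $\A^n$ in this cover. The preimage of the coordinate planes is then the support of a complete intersection of ample divisors. Its components carry no non-trivial stratified bundle, and the way they meet is a presentation of the group. A Lefschetz theorem, applied twice, carries the information from this reducible surface to the ambient variety, and from there to a general surface section. The remaining relations are imposed by dividing by wild inertia groups.

\medskip

Several ideas are borrowed. The cover is modelled on Deligne--Lusztig varieties \cite{DL76}. Gieseker \cite{Gie73} obtained stratified bundles from representations of a discrete group by algebraizing along a degenerate curve. The use of Lefschetz conditions for stratified bundles on the complement of a small boundary comes from \cite[Thm.~3.5]{ES16}. Groups generated by subgroups which pairwise generate groups of class $2$, and their maps onto Steinberg groups, are the tool with which Ershov and Jaikin-Zapirain \cite{EJ10} prove property (T). The induction on words in Proposition~\ref{prop:pres} is of the kind used by Krsti\'c and McCool \cite{KM99}.

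\section{Descent and a Lefschetz theorem}\label{sec:descent}

Throughout, $k$ is algebraically closed of characteristic $p>0$, and $\ell\ne p$ is a prime. Schemes are quasi-projective over $k$ unless we say otherwise.

An {\it $F$-divided bundle} on $T$ is a sequence of vector bundles $E_\nu$, $\nu\in\N$, with isomorphisms $F^*E_{\nu+1}\cong E_\nu$. They form a $k$-linear tensor category $\Fdiv(T)$. For $T$ smooth, this is the category of stratified bundles, that is of $\sO$-coherent $\mathcal D$-modules (\cite[Thm.~1.3]{Gie75}). The fibre of an object is the fibre of $E_0$. The objects $\sO\otimes_kM$, for a vector space $M$, are called trivial. If a finite group $G$ acts on $T$, we write $\Fdiv^G(T)$ for the category of equivariant objects. All equivalences below are $k$-linear tensor equivalences. We use the following known facts.
\begin{itemize}
\item[(F1)] A finite universal homeomorphism, for example a nilpotent thickening, induces an equivalence on $\Fdiv$, as a power of Frobenius factors through it (\cite[Prop.~3.3]{ES16}).
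\item[(F2)] $F$-divided coherent sheaves are locally free. If $T$ is connected, $\Fdiv(T)$ is Tannakian, so a morphism is determined by its effect on one fibre (\cite[\S3]{ES16}).
\item[(F3)] On a simply connected smooth projective variety all objects are trivial (\cite{EM10}).
\item[(F4)] Finite \'etale covers of $T$ are the same as commutative algebras in $\Fdiv(T)$ with \'etale fibres (see \cite{dS07}). Hence an equivalence $\Fdiv(T)\cong\Rep(\Gamma)$ identifies $\pet(T)$ with the profinite completion $\widehat\Gamma$.
\end{itemize}

\begin{lem}\label{lem:descent}
\begin{itemize}
\item[i)] Let $f:T'\to T$ be proper and surjective. If its closed fibres are connected and carry only trivial objects, then $f^*:\Fdiv(T)\to\Fdiv(T')$ is an equivalence.
\item[ii)] Let a finite group $G$ act on $T'$. Pull-back identifies $\Fdiv(T'/G)$ with the full subcategory of $\Fdiv^G(T')$ of those objects for which the stabilizer of each closed point acts trivially on the fibre.
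\item[iii)] Let $(T_J)$ be a finite family of closed subsets covering $T$, stable under intersection. Then $\Fdiv(T)$ is the $2$-limit of the categories $\Fdiv(T_J)$.
\end{itemize}
\end{lem}
\begin{proof}
i) By Stein factorization and (F1), we may assume $f_*\sO_{T'}=\sO_T$. Then $f^*$ is fully faithful on vector bundles. By (F1), an object $E$ on $T'$ is compatibly trivial on all infinitesimal neighbourhoods of a closed fibre. By the theorem on formal functions, $f_*E_\nu$ is locally free and $f^*f_*E_\nu=E_\nu$.

ii) Let $f$ be the quotient map. By (F1), an equivariant object $E$ is canonically, thus equivariantly, isomorphic to $\widehat\sO_x\otimes E_x$ on the completion at a closed point $x$. Invariants commute with flat base change. So if the stabilizers act trivially, $(f_*E_\nu)^G$ is locally free and pulls back to $E_\nu$. Full faithfulness follows from $(f_*\sO_{T'})^G=\sO_{T'/G}$.

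iii) A vector bundle on the union of two closed subschemes is a pair of bundles with an isomorphism on the scheme-theoretic intersection (\cite[\S2]{Mil71}). By (F1) the scheme structures play no role. In general, write $T$ as the union of a maximal member $T_0$ and of the union $T'$ of the other members, and apply induction to $T'$ and $T_0\cap T'$.
\end{proof}

\begin{defn}
A {\it rational tree} is a non-empty connected projective scheme $C$ of dimension $\le1$ over an algebraically closed field, with $H^1(C,\Q_\ell)=0$. A normal scheme $T$, essentially of finite type over $k$, is {\it tree-like} if for each point $x$ of codimension $2$, the geometric closed fibre of some resolution of $\Spec\sO_{T,x}$ is a rational tree.
\end{defn}

Resolutions exist by \cite{Lip78}. A connected projective curve is a rational tree if and only if it is built by successively attaching components, each homeomorphic to its normalization $\PP^1$, at one point each. So one may use $\Z/\ell$ in place of $\Q_\ell$, and connected closed subsets of a rational tree are rational trees. By (F1), (F3) and Lemma~\ref{lem:descent} iii), a rational tree over $k$ carries only trivial objects.

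\begin{lem}\label{lem:tree}
Let $f:T'\to T$ be a morphism of normal schemes essentially of finite type over $k$.
\begin{itemize}
\item[i)] If $f$ is smooth and $T$ is tree-like, so is $T'$.
\item[ii)] If $f$ is the quotient by a finite group and $T'$ is tree-like, so is $T$.
\item[iii)] If $f$ is a finite universal homeomorphism, $T$ is tree-like if and only if $T'$ is.
\end{itemize}
\end{lem}
\begin{proof}
For i), a point of codimension $2$ of $T'$ either is regular or maps to a point of codimension $2$, and then one pulls back a resolution.

Next, if one resolution of $\Spec\sO_{T',x}$ has geometric closed fibre with $H^1=0$, then so has every normal modification. Indeed, the modification is dominated by an iterated blow-up of the resolution at closed points. Such blow-ups do not change $H^1$ of the fibre, and a proper map with geometrically connected fibres is injective on $H^1$.

For ii), let $\widetilde T$ be a resolution of $\Spec\sO_{T,x}$, and let $h:\widetilde T'\to\widetilde T$ be its normalization in the ring of rational functions of $T'$. As $h$ is a finite group quotient, $\Q_\ell$ is a direct summand of $h_*\Q_\ell$. So $H^1$ of the geometric closed fibre of $\widetilde T$ injects into that of $\widetilde T'$, which vanishes. The same argument gives one direction of iii). The other one follows by factoring a power of Frobenius through $f$.
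\end{proof}

A {\it surface section} of a projective variety $B\subset\PP^M$ of dimension $n$ is an intersection of $B$ with $n-2$ hyperplanes which has dimension $2$. It is the preimage of a plane under a finite linear projection $B\to\PP^n$.

\begin{lem}\label{lem:bertini}
Let $B^\circ\subset B$ be open with complement of codimension $\ge3$. Let $W$ be normal, tree-like, of pure dimension $n$ and finite over $B^\circ$, with an action of a finite group $G$ over $B^\circ$. Then there are a surface section $S$ of $B$ contained in $B^\circ$, a smooth projective $G$-scheme $T$ of pure dimension $2$, and an equivariant morphism $T\to W_S=W\times_BS$ all of whose closed fibres are rational trees.
\end{lem}
\begin{proof}
Let $K$ be the function field of the Grassmannian of linear subspaces of codimension $n-2$, and let $W_K$ be the preimage of the generic section. It is projective over $K$ of dimension $2$. It is a localization of the incidence scheme, which is smooth over $W$, so it is normal and tree-like.

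The minimal resolution of the normalization of $(W_{\bar K})_{\rm red}$ is $G$-equivariant, and descends to a finite extension $K'$ of $K$. Write $K'$ as a purely inseparable extension of a separable extension of $K$. This shows that the normalization of $(W_{K'})_{\rm red}$ is universally homeomorphic to $W_{K'}$, and by Lemma~\ref{lem:tree} that it is tree-like. Thus the geometric fibres of the resolution over $W_{K'}$ are rational trees. We spread out over a variety with function field $K'$. As the direct images of $\Z/\ell$ are constructible and commute with base change, a general closed fibre has the required properties.
\end{proof}

\begin{defn}
Let $X$ be normal. Let $\Fdiv^\flat(X)$ be the category of $F$-divided objects in the colimit of the categories of vector bundles on the open subsets of $X$ with complement of codimension $\ge3$. So the open subset on which $E_\nu$ is defined may depend on $\nu$. The functor $\Fdiv(X)\to\Fdiv^\flat(X)$ is fully faithful. We call $X$ {\it pure} if it is an equivalence.
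\end{defn}

Purity says that the reflexive extensions of the $E_\nu$ are locally free. So $X$ is pure if it is covered by pure open subsets. By the argument of (F1), purity is invariant under finite universal homeomorphisms of normal schemes.

\begin{lem}\label{lem:pure}
Smooth schemes are pure. If $T$ is a tree-like normal surface, any scheme $X$ which is \'etale over $T\times\A^r$ is pure.
\end{lem}
\begin{proof}
On a smooth scheme, Frobenius is flat, so it commutes with reflexive extension across closed subsets of codimension $\ge2$. The extensions are locally free by (F2).

For the second assertion, pull back a resolution of $T$ to a resolution $\widetilde X\to X$. Its fibres are rational trees, so the preimage of a subset of codimension $\ge3$ has codimension $\ge2$. By what we just saw, an object of $\Fdiv^\flat(X)$ extends to an object of $\Fdiv(\widetilde X)$. This descends to $X$ by Lemma~\ref{lem:descent} i).
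\end{proof}

\begin{prop}\label{prop:lef}
Let $\bar X$ be a normal projective variety of dimension $n\ge3$, let $\pi:\bar X\to\PP^n$ be finite, and let $Y$ be the preimage of a plane $L$. Let $X\supset Y$ be an open subset which is Cohen--Macaulay and pure. Then the restriction $\Fdiv(X)\to\Fdiv(Y)$ is an equivalence.
\end{prop}
\begin{proof}
The pair $(\PP^n,L)$ satisfies the effective Lefschetz condition \cite[IV, Thm.~1.5]{Har70}: completion is an equivalence from germs of vector bundles along $L$ to vector bundles on the formal completion along $L$. Since $X$ is Cohen--Macaulay, $\pi$ is flat over a neighbourhood of $L$. So the direct image of a formal bundle along $Y$ is a formal bundle along $L$, with a module structure over the completion of the bundle of algebras $\pi_*\sO$. We algebraize it together with this structure, and likewise for morphisms. The resulting coherent sheaf near $Y$ is locally free, as its completion is. Hence completion is an equivalence from germs of bundles along $Y$ to formal bundles along $Y$.

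By (F1), $\Fdiv(Y)$ is the category of $F$-divided formal bundles along $Y$, thus of $F$-divided germs. A closed subset of $\bar X$ disjoint from $Y$ has image disjoint from $L$, so it has codimension $\ge3$. Therefore morphisms extend to $X$ by normality, and objects by purity.
\end{proof}

\section{A cover of a toric variety}\label{sec:cover}

We fix $n\ge3$. Let $q=p^e$ be the least power of $p$ with $q\ge n$, and set $m=q+1$. If $V$ is a finite dimensional $\F_p$-vector space and $v$ is a vector of $V$ with coefficients in a perfect field, $v^{[s]}$ is obtained by raising the coefficients to the power $p^s$, for $s\in\Z$. We call $v\in V\otimes k$ {\it irrational} if it lies in no hyperplane defined over $\F_p$. By Moore's determinant, this means that any $\dim V$ consecutive twists $v^{[s]}$ are linearly independent.

\begin{defn}\label{defn:datum}
A {\it Heisenberg datum} consists of finite dimensional $\F_p$-vector spaces $V_i\neq0$, $1\le i\le n$, and of surjective linear maps $V_i\otimes V_j\to V_{ij}$, $u\otimes v\mapsto u\cdot v$, for $i<j$. It is {\it admissible} if there are irrational vectors $\lambda_i\in V_i\otimes k$ with
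\begin{equation}\label{eq:adm}
\lambda_i^{[s]}\cdot\lambda_j=0\qquad\text{for all } i<j \text{ and } |s|\le e.
\end{equation}
\end{defn}

We make $\F_p\oplus\bigoplus V_i\oplus\bigoplus V_{ij}$ into an associative algebra by declaring all other products of elements of the $V_i$ and $V_{ij}$ to be zero. Let $G_0$ be the finite $p$-group of elements with constant term $1$. For $J\subset\{1,\dots,n\}$, let $H_J$ be the subgroup of elements involving only indices in $J$. It is a retract of $G_0$, and it is generated by the $H_i=V_i$, $i\in J$. The group $H_{ij}$ is generated by $V_i$, $V_j$ and the central subgroup $V_{ij}$, with defining relations $[u,v]=u\cdot v$. Here $[a,b]=aba^{-1}b^{-1}$. We set
\[
\Gamma_0=\varinjlim_{|J|\le2}H_J ,
\]
the amalgam of the finite groups $H_{ij}$ along the $V_i$. The rest of the section proves the following.

\begin{thm}\label{thm:cover}
Given an admissible datum, there are a normal projective variety $\bar X$ of dimension $n$ with an action of $G_0$, and an open subset $B^\circ$ of $B=\bar X/G_0$ with complement of codimension $3$, whose preimage $X\subset\bar X$ has the following properties.
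\begin{itemize}
\item[i)] $X$ is Cohen--Macaulay, tree-like and pure.
\item[ii)] There is an equivalence $\Fdiv^{G_0}(X)\to\Rep(\Gamma_0)$, $E\mapsto\rho_E$.
\item[iii)] Let $g\in G_0$ fix $x\in X(k)$. Say that $(x,g)$ has type $\gamma\in\Gamma_0$ if, for all $E$, the element $g$ acts trivially on $E_x$ exactly when $\rho_E(\gamma)=1$. Then each $(x,g)$ has a type in $\bigcup H_{ij}$. If $S\subset B^\circ$ is a surface section of $B$, each $\gamma\in\bigcup H_{ij}$ is the type of a pair $(x,g)$ with $x$ above $S$.
\end{itemize}
\end{thm}

\subsection{The base}
Consider the polyhedron
\[
P=\Big\{u\in\R^n:\ u_i\ge0,\ \ mu_i\le1+\sum_{l\ne i}u_l\ \text{ for all } i\Big\}.
\]
It is bounded, since $(m-n+1)\sum u_i\le n$ on it. The two inequalities of index $i$ are never both equalities on $P$. So $P$ is combinatorially a cube, with vertices $u^J=(m+1-|J|)^{-1}\sum_{i\in J}e_i$ for $J\subset\{1,\dots,n\}$. Its inner normals are the $e_i$ and the $f_i=-me_i+\sum_{l\ne i}e_l$.

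Let $B$ be the associated projective toric variety, with torus coordinates $t_1,\dots,t_n$. Let $D_i^0$ and $D_i$ be the divisors given by $e_i$ and $f_i$. They are disjoint, and
\[
\ord_{D_i}t_i=-m,\qquad \ord_{D_i}t_l=1\quad(l\ne i).
\]
The affine chart $U_J$ of the vertex $u^J$ is the complement of the $D_i^0$, $i\in J$, and of the $D_l$, $l\notin J$. Thus $U_\emptyset=\A^n$. We set $B^\circ=\bigcup_{|J|\le2}U_J$. Its complement is the union of the triple intersections of the $D_i$. Let $B_J=\bigcap_{l\notin J}D_l^0$. It is the closure of the coordinate subspace $\A^J$, and it is covered by the $U_I$, $I\subset J$.

The charts are read off from the cones. One has
\begin{equation}\label{eq:Ui}
U_i=\Spec k[w,y_l\ (l\ne i)]\big/\mu_m,\qquad t_i=w^{-m},\quad t_l=wy_l,
\end{equation}
where $\zeta\in\mu_m$ acts by $(w,y)\mapsto(\zeta w,\zeta^{-1}y)$. This action is free outside the origin, and $m$ is prime to $p$. The functions $t_i$, $t_j$ and $y_l=t_l^{\,q}t_it_j$, $l\neq i,j$, define a finite universal homeomorphism
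\begin{equation}\label{eq:Uij}
U_{ij}\to(B_{ij}\cap U_{ij})\times\A^{n-2}.
\end{equation}
Indeed, $y_l$ has order $q-m+1=0$ along $D_i$ and $D_j$. So the map of lattices, which has index $q^{n-2}$, carries the cone of $U_{ij}$ onto the product cone.

\subsection{The cover}
Consider the equations over $\A^n$
\begin{equation}\label{eq:lang}
\alpha_i^{[1]}-\alpha_i=t_i\lambda_i,\qquad z_{ij}^{[1]}-z_{ij}=\alpha_i\cdot t_j\lambda_j\quad(i<j),
\end{equation}
where $\alpha_i$ and $z_{ij}$ are points of the affine spaces attached to $V_i$ and $V_{ij}$. With $h=1+\sum\alpha_i+\sum z_{ij}$, they read $h^{[1]}=h\,(1+\sum t_i\lambda_i)$. So they define a $G_0$-torsor over $\A^n$, where $G_0$ multiplies $h$ on the left. Let $o$ be its point $t=0$, $h=1$. Its restriction to $\A^J$ is induced from the $H_J$-torsor $T_J^\circ\ni o$ defined by the equations with indices in $J$.

The curve $T_i^\circ$ is connected. Indeed, its quotient by the kernel of a non-zero linear form $\varphi$ on $V_i$ is $a^p-a=\varphi(\lambda_i)t_i$, and $\varphi(\lambda_i)\ne0$. As the $V_i$, $i\in J$, generate $H_J$, all $T_J^\circ$ are connected. Let $T_J$ be the normalization of $B_J$ in $T_J^\circ$, and set $\bar X=T_{\{1,\dots,n\}}$.

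The curve $T_i^\circ$ is a smooth connected subgroup of a vector group, so it is an affine line. Hence $T_i\cong\PP^1$, and $T_i\to B_i$ is totally ramified at $t_i=\infty$.

\begin{claim}\label{claim:surface}
The surface $T_{ij}$ is tree-like and carries only trivial objects. It has a single point above the torus fixed point $c=B_{ij}\cap D_i\cap D_j$.
\end{claim}
\begin{proof}
The projection $T_{ij}^\circ\to T_j^\circ\cong\A^1$ is smooth. For fixed $t_j$, the equations \eqref{eq:lang} in $(t_i,\alpha_i,z_{ij})$ are additive. So the generic fibre is a smooth connected unipotent group of dimension $1$. It becomes $\mathbb G_a$ after base change by a power of the Frobenius of $T_j^\circ$. Thus there is a finite universal homeomorphism $T'\to T_{ij}$, where $T'$ is normal and has an open subset $\A^1\times C$ with $C\subset\A^1$ dense and open.

Resolve the birational map $\PP^1\times\PP^1\dashrightarrow T'$ by blowing up points outside $\A^1\times C$. We obtain a smooth rational surface $T''\to T'$, in which the complement of $\A^1\times C$ is a rational tree. This complement contains all fibres of positive dimension, so $T'$ is tree-like. The first assertion now follows from Lemma~\ref{lem:tree} iii), Lemma~\ref{lem:descent} i) and (F3).

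The $(V_i\times V_j)$-cover $T_{ij}/V_{ij}\to B_{ij}$ has inertia group $V_i$ along $D_i\cap B_{ij}$, and $V_j$ along $D_j\cap B_{ij}$. So the stabilizer in $H_{ij}$ of a point above $c$ maps onto $V_i\times V_j$. It then contains all commutators $u\cdot v$, so it is $H_{ij}$.
\end{proof}

For $|J|\le2$, let $\widetilde U_J$ be the normalization of $U_J$ in the field $k(T_J)(t_l,\ l\notin J)$. Let $C_i$ be the normalization of $\Spec k[w]$ in $k(T_i)(w)$. It is a smooth curve, with a single point above $w=0$ because $m$ is prime to $p$. By \eqref{eq:Ui} and \eqref{eq:Uij}, we have an equality and a finite universal homeomorphism
\begin{equation}\label{eq:charts}
\widetilde U_i=(C_i\times\A^{n-1})/\mu_m,\qquad\quad \widetilde U_{ij}\to T_{ij}|_{U_{ij}}\times\A^{n-2}.
\end{equation}
The next claim is where \eqref{eq:adm} is used.

\begin{claim}\label{claim:etale}
For $|J|\le2$, the finite morphism $X|_{U_J}\to\widetilde U_J$ is \'etale.
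\end{claim}
\begin{proof}
It suffices to write the equations \eqref{eq:lang} which involve an index outside $J$ as a tower of Artin--Schreier equations with regular right hand sides. By normality, regularity can be tested on the divisors above the $D_i$, $i\in J$.

For $l\notin J$, the function $t_l$ is regular on $U_J$. This settles the equations for $\alpha_l$, and then those for $z_{ll'}$ with $l,l'\notin J$. Let $i\in J$ and $l\notin J$. If $i<l$, the right hand side for $z_{il}$ is $t_l\,\alpha_i\cdot\lambda_l$. If $l<i$, we replace $z_{li}$ by $z'=\alpha_l\cdot\alpha_i-z_{li}$, which satisfies
\[
z'^{[1]}-z'=t_l\,\lambda_l\cdot\alpha_i^{[1]}.
\]
In both cases a pole can only occur above $D_i$, since elsewhere $t_i$, thus $\alpha_i$, is regular. In the perfect closure of the function field one has $\alpha_i^{[s+1]}=\alpha_i^{[s]}+t_i^{p^s}\lambda_i^{[s]}$. So \eqref{eq:adm} gives
\[
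\alpha_i\cdot\lambda_l=\alpha_i^{[-e]}\cdot\lambda_l\quad(i<l),\qquad \lambda_l\cdot\alpha_i^{[1]}=\lambda_l\cdot\alpha_i^{[-e]}\quad(l<i).
\]
For any extension of the valuation $\ord_{D_i}$, the coordinates of $\alpha_i$ have order $-m/p$. Those of $\alpha_i^{[-e]}$ thus have order $-m/(pq)\ge-1$. As $t_l$ has order $1$, the right hand sides are regular.
\end{proof}

Let $Y_J\subset X$ be the reduced preimage of $B_J$, for $|J|\le 2$.

\begin{claim}\label{claim:Y}
The normalization of $Y_J$ is $G_0\times^{H_J}T_J$, and it maps to $Y_J$ by a universal homeomorphism.
\end{claim}
\begin{proof}
Let $I\subset J$. By \eqref{eq:charts}, the reduced preimage of $B_J$ in $\widetilde U_I$ is $\A^J$ if $I=\emptyset$, is $(C_i\times\A^{|J|-1})/\mu_m$ if $I=\{i\}$, and is universally homeomorphic to $T_J|_{U_J}$ if $|I|=2$. So by Claim~\ref{claim:etale}, $Y_J$ is geometrically unibranch of pure dimension $|J|$. Its part above $\A^J$ is therefore dense, and this part is $G_0\times^{H_J}T_J^\circ$.
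\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
We prove i). Above $U_\emptyset$, the variety $X$ is smooth. We look at the other charts.

Above $U_{ij}$, Claim~\ref{claim:etale}, \eqref{eq:charts} and the topological invariance of the \'etale site give a finite universal homeomorphism from $X|_{U_{ij}}$ to a scheme \'etale over $T_{ij}\times\A^{n-2}$. So $X|_{U_{ij}}$ is tree-like and pure, by Claim~\ref{claim:surface} and Lemmas~\ref{lem:tree} and \ref{lem:pure}. Let $A$ be the ring of $\widetilde U_{ij}$, and $A'$ that of $T_{ij}|_{U_{ij}}$. The torus which rescales the $t_l$, $l\ne i,j$, acts on $A$. So $A=\bigoplus_{d\in\N^{n-2}}M_d\,t^d$ with $A'$-modules $M_d\subset k(T_{ij})$. The divisor of $y_l$ on $U_{ij}$ is $qD_l^0$, and the non-zero elements of $k(T_{ij})$ are units along $D_l^0$. Hence multiplication by $y_l$ is a bijection from weight $d$ to weight $d+qe_l$, and
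\[
A\cong\bigoplus_{0\le d_l<q}M_d\otimes_kk[y]
\]
as an $A'[y]$-module. As $A$ is normal, this module is reflexive. So each $M_d$ is a reflexive module on a normal surface, thus is Cohen--Macaulay. Therefore $A$ is Cohen--Macaulay, and so is $X|_{U_{ij}}$.

Above $U_i$, one has $X|_{U_i}=X^\sharp/\mu_m$, where $X^\sharp=X|_{U_i}\times_{\widetilde U_i}(C_i\times\A^{n-1})$ is smooth. The action is free except for finitely many fixed points, one above each point at infinity of $Y_i$. So $X|_{U_i}$ is Cohen--Macaulay and is smooth in codimension $2$.

It remains to extend an object $E\in\Fdiv^\flat(X)$ over $X|_{U_i}$. Its pull-back to $X^\sharp$ extends to an equivariant object. By Lemma~\ref{lem:descent} ii), we have to show that $\mu_m$ acts trivially on the fibre $M$ at a fixed point $x^\sharp$. The image of $x^\sharp$ is the point $\infty$ of a component $T\cong\PP^1$ of $Y_i$. On $T\setminus\{\infty\}$, which lies above $U_\emptyset$, the object $E$ is an $F$-divided bundle. The curve $y=0$ in $X^\sharp$ is, near $x^\sharp$, a totally ramified $\mu_m$-cover of $T$. Its completion is thus isomorphic to that at $\infty$ of the $m$-th power map $\kappa:\PP^1\to T$. So $\kappa^*E$ extends to a $\mu_m$-equivariant object on $\PP^1$ with fibre $M$ at $\infty$. By (F3), this object is $\sO\otimes M$. At the fixed point $0$ it is a pull-back from $T$, so the action on $M$ is trivial. This proves i).

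\medskip

We prove ii). Choose $d\ge1$ such that all $du^J$ are integral. They define sections $s_J$ of an ample line bundle on $B$, and $s_J$ is invertible exactly on $U_J$. Set $\sigma_r=\sum_{|J|=r}s_J$ for $0\le r\le n$. For $b\in B$, let $J(b)=\{i:\ b\notin D_i^0\}$. Then $b\in U_{J(b)}$, and $b\notin U_J$ unless $J\subset J(b)$. So $\sigma_r(b)\ne0$ for $r=|J(b)|$, and $\sigma_r(b)=0$ for $r>|J(b)|$. Hence $(\sigma_0:\dots:\sigma_n)$ is a morphism $B\to\PP^n$. It is finite by ampleness, and the preimage of the plane $\sigma_3=\dots=\sigma_n=0$ has support $\bigcup B_{ij}$.

By i), Proposition~\ref{prop:lef} and (F1), restriction from $X$ to $Y=\bigcup Y_{ij}$ is an equivalence on $\Fdiv$, thus also on $\Fdiv^{G_0}$. By Claims~\ref{claim:surface} and \ref{claim:Y}, the fibre at $o$ gives equivalences
\[
\Fdiv^{G_0}(Y_J)\cong\Fdiv^{H_J}(T_J)\cong\Rep(H_J),\qquad|J|\le2,
\]
which are compatible with restriction to smaller $J$. Since $Y_I\cap Y_J=Y_{I\cap J}$, Lemma~\ref{lem:descent} iii) shows that an object of $\Fdiv^{G_0}(Y)$ is a vector space with compatible actions of the $H_J$, $|J|\le2$. This is a representation of $\Gamma_0$.

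\medskip

We prove iii). If $x\in T_{ij}$ is fixed by $\gamma\in H_{ij}$, then $(x,\gamma)$ has type $\gamma$, since $E|_{T_{ij}}=\sO\otimes\rho_E$. Here we identify $T_{ij}$ with a connected component of $Y_{ij}$. By Claim~\ref{claim:Y}, any pair $(x,g)$ with $x\in Y$ is conjugate under $G_0$ to one of these. Moreover, by (F2), types do not change when $x$ moves in a connected subscheme fixed pointwise by $g$.

For $|J|\le2$, put $D_J=U_J\cap\bigcap_{i\in J}D_i$. Its reduced preimage in $\widetilde U_J$ maps bijectively to $D_J$, by \eqref{eq:charts} and Claim~\ref{claim:surface}. So this preimage is connected, and $G_0$ acts trivially on it. By Claim~\ref{claim:etale}, the reduced preimage of $D_J$ in $X$ is a finite \'etale cover of it, on which $G_0$ acts by deck transformations. Consequently, each connected component surjects onto $D_J$, and an element of $G_0$ which fixes one of its points fixes all of them.

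Now any $x\in X$ lies above some $D_J$, and $D_J$ meets $B_J$. So $(x,g)$ can be moved into $Y$, which gives the first assertion. For the second one, $\gamma\in H_{ij}$ fixes the point of $T_{ij}$ above $c$, hence fixes the component through this point above $D_{\{i,j\}}$. The surface $S$ meets $D_i\cap D_j$ for dimension reasons, and as $S\subset B^\circ$, it does so inside $D_{\{i,j\}}$.
\end{proof}

\section{First main theorem}\label{sec:first}

We now pass from the equivariant statement of Theorem~\ref{thm:cover} to smooth projective surfaces, and add relations.

\begin{thm}\label{thm:first}
Fix an admissible Heisenberg datum. Let $\Gamma$ be the quotient of $\Gamma_0$ by the normal subgroup generated by any subset of $\bigcup H_{ij}$. Then there is a smooth connected projective surface $\Sigma$ over $k$ with
\[
\Fdiv(\Sigma)\cong\Rep(\Gamma),\qquad\pet(\Sigma)\cong\widehat\Gamma .
\]
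\end{thm}

For a surjection $\phi:\Gamma_0\to G$ onto a finite group, let $\Gamma_\phi$ be the quotient of $\Gamma_0$ by the normal subgroup generated by the $H_{ij}\cap\ker\phi$.

\begin{prop}\label{prop:T}
There are a smooth connected projective surface $T$ with an action of $G$, and an equivalence $\Fdiv^G(T)\cong\Rep(\Gamma_\phi)$ which takes $\sO\otimes M$ to $M$ for each $M\in\Rep(G)$.
\end{prop}
\begin{proof}
The algebra $k^G$ of functions on $G$ has commuting actions of $\Gamma_0$ and of $G$, by left and right translations. By Theorem~\ref{thm:cover} ii) and (F4), it defines an algebra $\sA$ in $\Fdiv^{G_0}(X)$, and a $G_0$-equivariant $G$-torsor $Z=\Spec\sA\to X$. By Lemma~\ref{lem:tree}, $W=Z/G_0$ is tree-like. We choose $S$ and $T\to W_S$ as in Lemma~\ref{lem:bertini}.

By \'etale descent and Proposition~\ref{prop:lef},
\[
\Fdiv^{G_0\times G}(Z_S)\cong\Fdiv^{G_0}(X_S)\cong\Fdiv^{G_0}(X)\cong\Rep(\Gamma_0),
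\]
and $\sO\otimes M$ corresponds to $(k^G\otimes M)^G=M$. The morphism $Z_S/G_0\to W_S$ is a finite universal homeomorphism. So by Lemma~\ref{lem:descent} i) and ii), $\Fdiv^G(T)$ is the full subcategory of those objects for which the $G_0$-stabilizers of the points of $Z_S$ act trivially on the fibres.

The action of $G_0$ on $Z$ commutes with that of $G$. Hence $g\in G_0$ fixes a point of $Z$ above $x\in X$ if and only if it fixes $x$ and acts trivially on $\sA_x$. If $(x,g)$ has type $\gamma$, the latter means $\phi(\gamma)=1$. By Theorem~\ref{thm:cover} iii), our subcategory thus consists of the representations which kill all $H_{ij}\cap\ker\phi$.

Finally, the number of connected components of $T$ is the dimension of ${\rm Hom}(\sO,\sO\otimes k^G)$ in $\Fdiv^G(T)$. This space is $(k^G)^{\Gamma_\phi}=k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
The set $\bigcup H_{ij}$ is finite. So there is a finite quotient $G$ of $\Gamma$ such that any element of $\bigcup H_{ij}$ which dies in $G$ dies in all finite quotients of $\Gamma$. Let $\phi:\Gamma_0\to G$ be the induced map. Then $\Gamma_\phi$ is a quotient of $\Gamma$ by elements which die in all finite quotients. Finitely generated linear groups are residually finite (\cite{Mal40}), so $\Rep(\Gamma_\phi)=\Rep(\Gamma)$.

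We take $T$ from Proposition~\ref{prop:T} and apply the construction of Godeaux and Serre \cite{Ser58}. The group $G$ acts on $\PP=\PP(k[G]^{\oplus3})$, freely outside a closed subset of codimension $\ge3$. A general surface section $\Sigma$ of $(T\times\PP)/G$ is thus smooth, and its preimage $\Sigma'\subset T\times\PP$ is a $G$-torsor over $\Sigma$. By Proposition~\ref{prop:lef}, Lemma~\ref{lem:descent} i) and (F3),
\[
\Fdiv(\Sigma)\cong\Fdiv^G(\Sigma')\cong\Fdiv^G(T\times\PP)\cong\Fdiv^G(T)\cong\Rep(\Gamma).
\]
In particular $\Sigma$ is connected, and (F4) gives its fundamental group.
\end{proof}

\begin{ex}
Let $\F=\F_{p^f}$ with $f\ge n(e+1)$. Assume that the $V_i$ and $V_{ij}$ are $\F$-vector spaces and that the products are $\F$-bilinear. Then the datum is admissible. Indeed, $V_i\otimes_{\F_p}k$ is a direct sum indexed by the embeddings $\F\to k$, that is by $\Z/f$. Twisting shifts the index by one, and summands with different indices multiply to zero. One takes $\lambda_i$ general in the summand of index $i(e+1)$. So Theorem~\ref{thm:first} applies to the Kac--Moody--Steinberg group over $\F$ of any graph on $n$ vertices (\cite{EJ10}), where $V_i=\F$, and $V_{ij}$ is $\F$ or $0$ according as $i$ and $j$ are adjacent or not.
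\end{ex}

\begin{rmk}
Admissibility cannot be dropped. For $p=2$, $n=3$ and $V_i=V_{ij}=\F_2$, the group $\Gamma_0$ is the hyperbolic triangle group of type $(4,4,4)$, which contains a surface group with finite index. The completion of a surface group is not the fundamental group of a smooth projective variety in characteristic $p$. Indeed, the $\Z_p$-rank of the abelianization of such a fundamental group is at most half its $\Z_\ell$-rank.
\end{rmk}

\section{Second main theorem}\label{sec:second}

Let $R$ be an associative ring with unit. The Steinberg group $\St_N(R)$ is generated by symbols $x_{ij}(u)$, additive in $u\in R$, for $1\le i\ne j\le N$, subject to
\begin{align}
[x_{ij}(u),x_{kl}(v)]&=1&&(j\ne k,\ i\ne l),\label{eq:a}\\
[x_{ij}(u),x_{jk}(v)]&=x_{ik}(uv)&&(i\ne k).\label{eq:b}
\end{align}
It maps to $GL_N(R)$ by elementary matrices. Given a homomorphism from $\St_N(R)$ to a group, the set of $u$ for which $x_{ij}(u)$ lies in the kernel is a two-sided ideal independent of $(i,j)$, by \eqref{eq:b}.

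\begin{thm}\label{thm:second}
Let $R$ be a finitely presented associative $\F_p$-algebra with unit, and let $N\ge1760$. Then there is a smooth connected projective surface $\Sigma$ over $k$ with
\[
\Fdiv(\Sigma)\cong\Rep(\St_N(R)),\qquad\pet(\Sigma)\cong\widehat{\St_N(R)} .
\]
\end{thm}

We have not tried to optimize the bound on $N$. We may assume $R\ne0$. Let $V\subset R$ be a finite dimensional subspace containing $1$. Let $\sF$ be the free algebra on a basis of a complement of $\F_p$ in $V$, and let $\sF_r$ be the span of the words of length $\le r$, so that $\sF_1=V$. We choose $V$ such that $\sF\to R$ is surjective, with kernel generated by elements of $\sF_2$. For example, if $R$ has a finite presentation with relations of degree $\le d$, where $d\geq 1$, the span of the monomials of degree $\le d$ will do.

Opposite root groups do not generate a nilpotent group, so we have to select half of the roots. We fix a tournament on $n=110$ vertices, that is exactly one arrow $a\to b$ or $b\to a$ for each pair $a\ne b$, with the property
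\begin{equation}\label{eq:tour}
\text{for distinct } a,b,c \text{ there is } d \text{ with } a\to d,\ \ d\to b,\ \ d\to c.
\end{equation}
It exists, as a random tournament fails with probability at most $n^3(7/8)^{n-3}<1$. Applying \eqref{eq:tour} twice, one sees that for $a\ne b$ there are at least two $d$ with $a\to d\to b$.

For this $n$ one has $e\le7$. We partition $\{1,\dots,N\}$ into blocks $I_1,\dots,I_n$ of size $\ge16\ge2e+2$. Let $V_a\subset M_N(R)$ consist of the matrices with entries in $V$ and support in $\bigcup_{a\to b}I_a\times I_b$. For $a<b$, $u\in V_a$ and $v\in V_b$, we set $u\cdot v=uv-vu$, and we let $V_{ab}\subset M_N(R)$ be the span of these elements. This is a Heisenberg datum. One has $V_aV_a=0$, and $V_bV_a=0$ if $a\to b$. It follows that $u\mapsto1+u$ defines homomorphisms $H_{ab}\to GL_N(R)$. Let $\Gamma$ be the quotient of $\Gamma_0$ by the normal subgroup generated by their kernels.

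\begin{lem}\label{lem:adm}
This datum is admissible.
\end{lem}
\begin{proof}
Let $r\ge2e+2$, and let $v\in k^r$ be an irrational row vector. There is a unique column vector $u$ with $v^{[s]}u=0$ for $-e\le s\le r-e-2$ and $v^{[r-e-1]}u=1$. The matrix with entries $v^{[r-e-1+s]}u^{[s']}$, $0\le s,s'<r$, is unitriangular, so $u$ is irrational. The pair $(u,v)$ depends algebraically on $v^{[-e]}$, which runs through a dense open subset of $\A^r$.

We choose such a pair $(u_a,v_a)$ for each block. Let $a\ne b$, and let $\beta$ be a non-zero bilinear form defined over $\F_p$. Since $u_a$ is irrational, $\beta(u_a,-)\ne0$, so $\beta(u_a,v_b)\ne0$ for a general choice. Hence we may assume that all $I_a\times I_b$-matrices $u_av_b$, $a\ne b$, are irrational. Then the elements
\[
\lambda_a=\sum_{a\to b}u_av_b\otimes w_{ab},\qquad w_{ab}\in V\otimes k,
\]
form a subspace of $V_a\otimes k$ which lies in no rational hyperplane, and a general one is irrational. For $|s|\le e$ one has $v_b^{[s]}u_b=0$ and $v_bu_b^{[s]}=0$ for all $b$. This gives \eqref{eq:adm}.
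\end{proof}

\begin{prop}\label{prop:pres}
The group $\Gamma$ is isomorphic to $\St_N(R)$.
\end{prop}
\begin{proof}
The matrices in $V_a$ and $V_b$ are strictly upper triangular for a suitable ordering of $\{1,\dots,N\}$. The upper triangular subgroup of $\St_N(R)$ injects into $GL_N(R)$, as its elements can be written as ordered products. So there is a homomorphism $\Gamma\to\St_N(R)$, and it is onto by \eqref{eq:b} and \eqref{eq:tour}. We construct a left inverse.

We use the following identity, valid in any group. If $a$ commutes with $c$, and $d=[b,c]$ commutes with $[a,b]$ and with $c$, then $[a,d]=[[a,b],c]$. Indeed,
\[
ada^{-1}=[[a,b]b,c]=d\,[[a,b],c]=[[a,b],c]\,d .
\]
So for distinct $i,j,k,l$ one has
\begin{equation}\label{eq:star}
[[x_{ij}(u),x_{jk}(v)],x_{kl}(w)]=[x_{ij}(u),[x_{jk}(v),x_{kl}(w)]],
\end{equation}
as soon as the two inner commutators are given by \eqref{eq:b} and the elements involved satisfy \eqref{eq:a}.

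\medskip

{\it Step 1: all roots.} Let $\Delta$ be a set of pairs $(i,j)$ with $i\ne j$. A {\it system} on $\Delta$ is a family of homomorphisms $x_{ij}:V\to\Gamma$, $(i,j)\in\Delta$, which satisfies \eqref{eq:a}, and satisfies \eqref{eq:b} whenever $u=1$ or $v=1$ and the three pairs lie in $\Delta$. Let $\Delta_1$ be the union of the $I_a\times I_b$ with $a\to b$, let $\Delta_2$ be the union of those with $a\ne b$, and let $\Delta_3$ be the set of all pairs. By the definition of $\Gamma$ we have a system on $\Delta_1$.

We show that a system on $\Delta=\Delta_s$ extends to $\Delta'=\Delta_{s+1}$, for $s=1,2$. Write $i\to j$ for $(i,j)\in\Delta$, and call $j$ a {\it middle index} for $(i,k)$ if $i\to j\to k$. For $(i,k)\in\Delta'$, the middle indices form a union of at least two blocks, so they are connected to each other by arrows. If $l\to j$ are both middle indices, apply \eqref{eq:star} to $i,l,j,k$, with one argument equal to $v$ and the others equal to $1$. It follows that the elements $[x_{ij}(v),x_{jk}(1)]$ and $[x_{ij}(1),x_{jk}(v)]$ coincide and do not depend on the middle index $j$. We call this element $x_{ik}(v)$. For $(i,k)\in\Delta$ it is the given one.

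To check \eqref{eq:a}, write $x_{ij}(u)$ with a middle index $j'\ne k,l$, and $x_{kl}(v)$ with a middle index different from $i,j,j'$. The factors of the first commutator then commute with those of the second. In particular $x_{ik}(v)$ commutes with its own factors, so it is additive in $v$.

We check \eqref{eq:b} for $(i,j),(j,k),(i,k)\in\Delta'$ and $u=1$ or $v=1$. It holds by definition if $i\to j\to k$. Assume next only that $j\to k$. There is $l$ with $i\to l\to j$ and $l\to k$: use \eqref{eq:tour} if $s=1$, and take $l$ in a new block if $s=2$. By \eqref{eq:star},
\[
[x_{ij}(u),x_{jk}(v)]=[x_{il}(1),[x_{lj}(u),x_{jk}(v)]]=[x_{il}(1),x_{lk}(uv)]=x_{ik}(uv).
\]
In general, choose $l$ outside the block of $i$ with $j\to l\to k$. By \eqref{eq:star} and the case just treated,
\[
[x_{ij}(u),x_{jk}(v)]=[[x_{ij}(u),x_{jl}(v)],x_{lk}(1)]=[x_{il}(uv),x_{lk}(1)]=x_{ik}(uv).
\]

\medskip

{\it Step 2: all words.} Assume that we have homomorphisms $x_{ij}:\sF_r\to\Gamma$ for all $i\ne j$, which satisfy \eqref{eq:a}, and satisfy \eqref{eq:b} for words $u,v$ of total length $\le r$. Step 1 provides them for $r=1$. Let $w=uv$ be a word of length $r+1$, with $u$ and $v$ non-empty. By \eqref{eq:star} with middle argument $1$, the element $[x_{ij}(u),x_{jk}(v)]$ does not depend on $j$. By \eqref{eq:star} with a letter as middle argument, it does not depend on the factorization. We call it $x_{ik}(w)$.

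Relation \eqref{eq:a} follows as in Step 1. It implies $x_{ik}(w)^p=[x_{ij}(u)^p,x_{jk}(v)]=1$, so $x_{ik}$ extends to a homomorphism on $\sF_{r+1}$. By \eqref{eq:star},
\[
[x_{ij}(1),x_{jk}(w)]=[[x_{ij}(1),x_{jl}(u)],x_{lk}(v)]=x_{ik}(w),
\]
and similarly $[x_{ij}(w),x_{jk}(1)]=x_{ik}(w)$. This completes the induction. As $x_{ik}$ commutes with $x_{ij}$ and $x_{jk}$, relation \eqref{eq:b} extends from words to all of $\sF$. We obtain a homomorphism $\St_N(\sF)\to\Gamma$.

\medskip

{\it Step 3: the relations of $R$.} Let $\sum u_sv_s\in\sF_2$, with $u_s,v_s\in V$, map to $0$ in $R$. Choose $(i,j),(j,k)\in\Delta_1$. Then $x_{ik}(\sum u_sv_s)=\prod[x_{ij}(u_s),x_{jk}(v_s)]$ comes from an element of some $H_{ab}$ with trivial image in $GL_N(R)$. So it is trivial in $\Gamma$. Hence $\St_N(\sF)\to\Gamma$ factors through $\St_N(R)$. The composite $\Gamma\to\St_N(R)\to\Gamma$ is the identity on generators.
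\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
Combine Lemma~\ref{lem:adm} and Proposition~\ref{prop:pres} with Theorem~\ref{thm:first}.
\end{proof}

\section{Some consequences}\label{sec:app}

We fix $N\ge1760$. Any finite quotient of $\St_N(R)$ factors through $\St_N(A)$ for a finite quotient ring $A$ of $R$. For a finite ring $A$, the kernel of $\St_N(A)\to GL_N(A)$ is central and equal to $K_2(A)$, by the stability theorem for $K_2$ (\cite{vdK76}, \cite{ST76}).

\subsection{An explicit fundamental group}

\begin{cor}
There is a smooth projective surface $\Sigma$ over $k$ with
\[
\pet(\Sigma)\cong\prod_vSL_N(\sO_v),
\]
where $\sO_v$ runs through the completions of $\F_p[t]$ at its maximal ideals.
\end{cor}
\begin{proof}
Take $R=\F_p[t]$. A finite quotient $A$ of $R$ is a product of truncated polynomial rings over finite fields, so $K_2(A)=0$ by \cite{DS75}. Thus $\St_N(A)=SL_N(A)$.
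\end{proof}

The product is also the profinite completion of $SL_N(\F_p[t])$, as this group lies between $\St_N(R)$ and the $SL_N(A)$. On $\Sigma$, the evaluations $t\mapsto c\in k$ yield a family of irreducible stratified bundles of rank $N$. The monodromy is infinite exactly when $c$ is transcendental over $\F_p$.

\subsection{Pro-$p$ fundamental groups}

Here we rely on a theorem of Ivanov-Pogodaev and Kanel-Belov \cite{IK14}: there is an infinite finitely presented semigroup $\Lambda$ with zero which satisfies the identity $x^9=0$.

\begin{cor}\label{cor:prop}
There is a smooth projective surface over $k$ whose \'etale fundamental group is an infinite pro-$p$ group.
\end{cor}
\begin{proof}
Let $I$ be the $\F_p$-algebra with basis $\Lambda\setminus\{0\}$, and let $R=\F_p\oplus I$. It is finitely presented, and the rings $A_r=R/I^r$ are finite. A finite dimensional algebra spanned by nilpotent elements is nilpotent, so each finite quotient of $R$ is a quotient of some $A_r$.

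The order of $A_r$ is unbounded. Otherwise $I^r=I^{r+1}$ for some $r$. Each of the finitely many products of $r$ generators of $\Lambda$ is then a right multiple of such a product. Iterating, each of them is a right multiple of an element $w$ with $w=ws$ for some $s\in\Lambda$. Then $w=ws^9=0$, so $I^r=0$, and $\Lambda$ would be finite.

Let $E_r$ be the image of $\St_N(A_r)$ in $GL_N(A_r)$. It is an extension of $SL_N(\F_p)$ by a finite $p$-group. Since $H_2(SL_N(\F_p),\Z)=0$ (\cite[\S5, \S9]{Mil71}), the group $H_2(E_r,\Z)$ is a finite $p$-group. As $\St_N(A_r)$ is a perfect central extension of $E_r$, the kernel $K_2(A_r)$ is a quotient of $H_2(E_r,\Z)$. So the kernel of $\St_N(A_r)\to SL_N(\F_p)$ is a finite $p$-group, of unbounded order. Hence the kernel of $\widehat{\St_N(R)}=\varprojlim\St_N(A_r)\to SL_N(\F_p)$ is an infinite pro-$p$ group. We take the corresponding \'etale cover of the surface of Theorem~\ref{thm:second}.
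\end{proof}

For $p=2$, one may take for $I$ instead the finitely presented non-nilpotent nil algebra of \cite{OAI26}. The passage from a nil algebra to a $2$-group through the Steinberg group is used there as well.

\subsection{Simply connected surfaces}

Bridson and Wilton proved that no algorithm decides whether a finitely presented group has a non-trivial finite quotient (\cite[Thm.~A]{BW15}). This transfers to the hypothesis of Gieseker's conjecture.

\begin{cor}
Fix $p$. No algorithm decides, given equations of a smooth projective geometrically connected surface $\Sigma$ over $\F_p$, whether $\pet(\Sigma_{\bar\F_p})$ is trivial.
\end{cor}
\begin{proof}
Let $k=\bar\F_p$, and let $\Pi$ be a group given by a finite presentation. Let $K$ be the barycentric subdivision of a finite connected simplicial complex with fundamental group $\Pi$, and let $d$ be the number of its vertices. The $\F_p$-algebra of the edge-path groupoid of $K$ is $R=M_d(\F_p[\Pi])$. The span $V$ of the paths of length $\le1$ generates $R$, with quadratic relations.

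A closed path of length $\le4$ in $K$ is homotopic to a closed path of length $\le2$ in the original complex, thus is null-homotopic. So the span of the paths of length $\le2$ injects into $M_d(\F_p)$ under the augmentation. Consider the datum attached to $(R,V)$ in Section~\ref{sec:second}, and the surjection $\phi:\Gamma_0\to G=SL_{Nd}(\F_p)$. By what we just saw, $H_{ab}\cap\ker\phi$ is the kernel of $H_{ab}\to GL_N(R)$. So $\Gamma_\phi=\St_N(R)$. Let $T$ be the surface of Proposition~\ref{prop:T}. We claim that $T$ is simply connected if and only if $\widehat\Pi=1$.

Assume $\widehat\Pi=1$. Then every finite quotient of $R$ is a quotient of $M_d(\F_p)$. As $K_2(M_d(\F_p))=K_2(\F_p)=0$, every finite quotient of $\Gamma_\phi$ factors through $G$, and by \cite{Mal40} so does every representation. So all objects of $\Fdiv^G(T)$ are of the form $\sO\otimes M$. Any $E\in\Fdiv(T)$ is a summand of the equivariant object $\bigoplus_gg^*E$, thus is trivial. By (F4), $T$ is simply connected. Conversely, if $T$ is simply connected, then by (F3) every representation of $\Gamma_\phi$ factors through $G$. Applied to $k[\bar\Pi]^{Nd}$, for a finite quotient $\bar\Pi$ of $\Pi$, this gives $\bar\Pi=1$.

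Equations for such a $T$ can be computed from the presentation of $\Pi$. The datum and $\phi$ are explicit, the $\lambda_a$ are found by search, and $\bar X$ is the normalization of an explicit variety. An equivariant $G$-torsor on $X$ with a point above $o$ is trivial on each curve $T_a\cong\PP^1$. It thus yields computable homomorphisms $V_a\to G$, which determine it by Theorem~\ref{thm:cover} ii). So we find $Z$ by enumerating torsors. We then enumerate surface sections $S$ and equivariant morphisms $T\to W_S$ until the conclusion of Lemma~\ref{lem:bertini}, which is a decidable condition, holds. All searches terminate, as the objects exist.

Finally, $T$ is defined over a finite field. Its Weil restriction to $\F_p$ is geometrically a product of conjugates of $T$. By \cite{Poo04}, a search finds successive smooth hypersurface sections over $\F_p$ which cut it down to a surface $\Sigma$. By the Lefschetz theorem, $\Sigma_{\bar\F_p}$ is simply connected if and only if $T$ is. An algorithm as in the statement would thus contradict \cite{BW15}.
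\end{proof}

\begin{thebibliography}{HOPS18}

\bibitem[BW15]{BW15} Bridson, M., Wilton, H.: {\it The triviality problem for profinite completions}, Invent. math. {\bf 202} (2015), 839--874.

\bibitem[DL76]{DL76} Deligne, P., Lusztig, G.: {\it Representations of reductive groups over finite fields}, Ann. of Math. {\bf 103} (1976), 103--161.

\bibitem[DS75]{DS75} Dennis, R. K., Stein, M.: {\it $K_2$ of discrete valuation rings}, Adv. Math. {\bf 18} (1975), 182--238.

\bibitem[dS07]{dS07} dos Santos, J. P.: {\it Fundamental group schemes for stratified sheaves}, J. Algebra {\bf 317} (2007), 691--713.

\bibitem[EJ10]{EJ10} Ershov, M., Jaikin-Zapirain, A.: {\it Property (T) for noncommutative universal lattices}, Invent. math. {\bf 179} (2010), 303--347.

\bibitem[EM10]{EM10} Esnault, H., Mehta, V.: {\it Simply connected projective manifolds in characteristic $p>0$ have no nontrivial stratified bundles}, Invent. math. {\bf 181} (2010), 449--465.

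\bibitem[ESS22]{ESS22} Esnault, H., Shusterman, M., Srinivas, V.: {\it Finite presentation of the tame fundamental group}, Selecta Math. {\bf 28} (2022), arXiv:2102.13424.

\bibitem[ES16]{ES16} Esnault, H., Srinivas, V.: {\it Simply connected varieties in characteristic $p>0$}, with an appendix by J.-B. Bost, Compos. Math. {\bf 152} (2016), 255--287.

\bibitem[ESSt23]{ESSt23} Esnault, H., Srinivas, V., Stix, J.: {\it An obstruction to lifting to characteristic $0$}, Algebr. Geom. {\bf 10} (2023), arXiv:2106.08381.

\bibitem[Gie73]{Gie73} Gieseker, D.: {\it Stable vector bundles and the Frobenius morphism}, Ann. Sci. \'Ec. Norm. Sup. {\bf 6} (1973), 95--101.

\bibitem[Gie75]{Gie75} Gieseker, D.: {\it Flat vector bundles and the fundamental group in non-zero characteristics}, Ann. Sc. Norm. Super. Pisa {\bf 2} (1975), 1--31.

\bibitem[HOPS18]{HOPS18} Harbater, D., Obus, A., Pries, R., Stevenson, K.: {\it Abhyankar's conjectures in Galois theory: current status and future directions}, Bull. Amer. Math. Soc. {\bf 55} (2018), 239--287.

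\bibitem[Har70]{Har70} Hartshorne, R.: {\it Ample subvarieties of algebraic varieties}, Lecture Notes in Math. {\bf 156}, Springer, 1970.

\bibitem[IK14]{IK14} Ivanov-Pogodaev, I., Kanel-Belov, A.: {\it Construction of an infinite finitely presented nilsemigroup} (in Russian), arXiv:1412.5221.

\bibitem[vdK76]{vdK76} van der Kallen, W.: {\it Injective stability for $K_2$}, Ann. Sci. \'Ec. Norm. Sup. {\bf 9} (1976), 503--515.

\bibitem[KM99]{KM99} Krsti\'c, S., McCool, J.: {\it Presenting $GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra {\bf 141} (1999), 175--183.

\bibitem[Lan25]{Lan25} Langer, A.: {\it Relative Gieseker's problem on $F$-divided bundles}, arXiv:2510.10583.

\bibitem[Lip78]{Lip78} Lipman, J.: {\it Desingularization of two-dimensional schemes}, Ann. of Math. {\bf 107} (1978), 151--207.

\bibitem[Mal40]{Mal40} Malcev, A.: {\it On isomorphic matrix representations of infinite groups}, Mat. Sbornik {\bf 8} (1940), 405--422.

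\bibitem[Mil71]{Mil71} Milnor, J.: {\it Introduction to algebraic $K$-theory}, Ann. of Math. Studies {\bf 72}, Princeton, 1971.

\bibitem[OAI26]{OAI26} OpenAI: {\it An infinite finitely presented periodic group} and {\it An infinite finitely presented residually finite $2$-group}, preprints (2026), github.com/openai/math.

\bibitem[Poo04]{Poo04} Poonen, B.: {\it Bertini theorems over finite fields}, Ann. of Math. {\bf 160} (2004), 1099--1127.

\bibitem[Ser58]{Ser58} Serre, J.-P.: {\it Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico (1958), 24--53.

\bibitem[SZ25]{SZ25} Sun, X., Zhang, L.: {\it The \'etale fundamental group and $F$-divided sheaves in characteristic $p>0$}, arXiv:2509.24360.

\bibitem[ST76]{ST76} Suslin, A., Tulenbaev, M.: {\it Stabilization theorem for the Milnor $K_2$-functor}, Zap. Nauchn. Sem. LOMI {\bf 64} (1976), 131--152.

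\end{thebibliography}

\end{document}
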